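\documentclass{article}

\usepackage{hyperref}
\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{amsthm}

\newtheorem{lemma}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{theorem}{Theorem}

\DeclareMathOperator\glin{GL}
\DeclareMathOperator\slin{SL}
\DeclareMathOperator\elem{E}
\DeclareMathOperator\stlin{St}
\DeclareMathOperator\Sh{Sh}
\DeclareMathOperator\sgn{sgn}
\DeclareMathOperator\rev{rev}
\DeclareMathOperator\sr{sr}

\newcommand{\K}{\mathrm K}
\newcommand{\B}{\mathrm B}
\newcommand{\FF}{\mathrm F}
\newcommand{\FP}{\mathrm{FP}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cW}{\mathcal W}
\newcommand{\cX}{\mathcal X}
\newcommand{\cO}{\mathcal O}

\title{The finiteness length of \(\slin_n(\Z[t])\)}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
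We prove that \(\slin_n(\Z[t])\) has a classifying space with finite \((n - 2)\)-skeleton for every \(n\), and that the same holds with \(\Z\) replaced by the ring of integers of any number field. These groups are known not to be of type \(\FP_{n - 1}\), so this determines their finiteness length.
\end{abstract}

\section{Introduction}

The Steinberg group \(\stlin_n(R)\), \(n \geq 3\), is the fundamental group of the Volodin space
\[X_n(R) = \bigcup_\sigma \B U_\sigma(R) \subseteq \B\glin_n(R),\]
where \(\sigma\) runs over the partial orders on \(\{1, \ldots, n\}\) and \(U_\sigma(R)\) are the corresponding groups of unitriangular matrices. The higher cells of this space are the syzygies between the Steinberg relations. The homotopy groups of the fiber \(V_n(R)\) of the inclusion are the unstable \(\K\)-groups \(\K_{i, n}(R) = \pi_{i - 1} V_n(R)\).

A classical use of Steinberg's presentation is to decide whether a linear group is finitely presented, and the same question can be asked about the syzygies. A group is of type \(\FF_m\) if it has a classifying space with finite \(m\)-skeleton. It is of type \(\FP_m\) if the trivial module \(\Z\) has a projective resolution that is finitely generated in degrees \(\leq m\). The largest \(m\) such that a group is of type \(\FF_m\) is its \textit{finiteness length}. The finiteness length of \(\slin_n(\mathbb F_q[t])\) is \(n - 2\). This was proved by H.~Abels and P.~Abramenko for large \(q\) \cite{Abels, Abramenko}, and for all \(q\) it is a case of the rank theorem of K.-U.~Bux, R.~K\"ohl, and S.~Witzel \cite{RankTheorem}. About \(\slin_n(\Z[t])\) the following is known:
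\begin{itemize}
\item it is not finitely generated for \(n = 2\) by H.~Nagao \cite{Nagao}, and it is finitely generated for \(n \geq 3\) by A.~Suslin \cite{SuslinSL};
\item it is not finitely presented for \(n = 3\) by S.~Krsti\'c and J.~McCool \cite{KrsticMcCool}, and it is finitely presented for \(n \geq 5\) by a theorem of U.~Rehmann and C.~Soul\'e \cite{RehmannSoule} together with stability for \(\K_2\);
\item it is not of type \(\FP_{n - 1}\) by K.-U.~Bux, A.~Mohammadi, and K.~Wortman \cite{BMW}, see also G.~Gandini \cite{Gandini}.
\end{itemize}
To our knowledge, the positive results in the literature stop at finite presentability.

In this paper we show that the upper bound from \cite{BMW} is sharp. Namely,
\begin{itemize}
\item \(\slin_n(\cO[t])\) has finiteness length exactly \(n - 2\) for every \(n \geq 2\) and every ring of integers \(\cO\) of a number field (theorem \ref{main});
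\item \(\K_{i, n}(R[t]) \cong \K_i(R)\) for every Dedekind domain \(R\) and \(2 \leq i \leq n - 2\) (theorem \ref{dedekind}).
\end{itemize}
The second statement is an ingredient of the first. For \(i = 2\) and \(n \geq 5\) it is due to M.~Tulenbaev \cite{Tulenbaev}, see also \cite{Sinchuk}. We do not treat polynomial rings in several variables or other root systems.

Our starting point is the method of \textit{root elimination}, by which E.~Voronetsky obtained presentations of relative Steinberg groups \cite{RelStU}. It says that a Steinberg group does not change if the root system is replaced by its quotient by a root. Applied to Steinberg pro-groups, it gives centrality of \(\K_2\) and excision \cite{Revisited, ProGroups, AInvariance}. After the preliminaries in section \ref{sec-volodin}, we prove in section \ref{sec-elim} that root elimination holds for the higher homotopy groups of Volodin spaces. In section \ref{sec-excision} we deduce excision, where an ideal of infinitesimal elements takes the place of a pro-ring. This is an unstable analogue of the excision theorem of A.~Suslin and M.~Wodzicki \cite{SuslinWodzicki}. Together with Suslin's stability theorem it shows that \(V_n(\cO[t])\) has finitely generated homotopy groups in degrees \(\leq n - 3\).

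Sections \ref{sec-hemi}--\ref{sec-degree} are independent of sections \ref{sec-elim}--\ref{sec-excision} and show that the degrees of polynomials in \(X_n(R[t])\) may be bounded in dimensions \(\leq n - 2\). As in \cite{RankTheorem}, this rests on the connectivity of hemisphere complexes. For buildings such connectivity is a theorem of B.~Schulz \cite{Schulz}, but over \(\Z\) the links that occur are not buildings. In proposition \ref{hemisphere} we prove a homological version of his theorem in type \(\mathsf A\) over an arbitrary ring. We keep his idea of moving an equatorial vertex to an opposite vertex off the equator, and we realize it by explicit shuffle operators. The passage from linear height functions to the norm follows R.~Bieri and B.~Renz \cite{BieriRenz}. The two parts are combined in section \ref{sec-main}.

\section{Volodin spaces} \label{sec-volodin}

All rings are commutative and unital. A map is \(d\)-\textit{connected} if its homotopy fibers are \((d - 1)\)-connected. For a pair of spaces this means that, up to homotopy, it has relative cells only in dimensions \(> d\). The empty space is \((-2)\)-connected. Posets are identified with their nerves.

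Let \(\cS\) be a finite set of \textit{indices} and \(M = \bigoplus_{i \in \cS} M_i\), where \(M_i\) are non-zero free modules of finite rank over a ring \(R\). Put \(M_J = \bigoplus_{i \in J} M_i\) for \(J \subseteq \cS\). Endomorphisms act on the right and are written as block matrices. For a partial order \(\sigma\) on \(\cS\) and an ideal \(I\) let \(U_\sigma(I)\) be the group of matrices \(u \equiv 1 \pmod I\) such that \(u_{ii} = 1\), and \(u_{ij} = 0\) for \(i \neq j\) unless \(i <_\sigma j\). A function \(z \colon \cS \to \R\) defines the order where \(i < j\) means \(z_i < z_j\). The corresponding group is denoted by \(U_z(I)\), and the level sets of \(z\) are called \textit{layers}.

The \textit{Volodin space} is the simplicial subset \(X(I) = \bigcup_\sigma \B U_\sigma(I)\) of the bar construction of \(\glin(M)\). The \textit{graph} of a simplex \(u = [u_1 | \ldots | u_m]\) has an edge \(i \to j\) if \(i \neq j\) and \((u_k)_{ij} \neq 0\) for some \(k\). Its transitive closure \(\sigma(u)\) is the least order such that \(u \in \B U_{\sigma(u)}\), and it can only decrease when we pass to a face.

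In the case \(\cS = \{1, \ldots, n\}\), \(M_i = R\) we write \(X_n(R)\). Let \(V_n(R)\) be the simplicial set of tuples \((g_0, \ldots, g_m)\) in \(\glin_n(R)\) such that all \(g_0^{-1} g_k\) lie in a common \(U_\sigma(R)\). The group \(\glin_n(R)\) acts freely on it with the quotient \(X_n(R)\), so \(V_n(R)\) is the homotopy fiber of \(X_n(R) \to \B\glin_n(R)\). This functor commutes with filtered colimits.

\begin{lemma} \label{cells}
Let \(\sigma\) be an order with \(c\) connected components and \(\partial \B U_\sigma(I)\) be the subspace of simplices \(u\) with \(\sigma(u) \neq \sigma\). Then the pair \((\B U_\sigma(I), \partial \B U_\sigma(I))\) is \((|\cS| - c - 1)\)-connected.
\end{lemma}
\begin{proof}
The order has \(h \geq |\cS| - c\) covering pairs. The entries at these positions give a surjective homomorphism from \(U_\sigma(I)\) to a product of \(h\) abelian groups. The subspace \(\partial \B U_\sigma(I)\) is the preimage of the fat wedge under the induced fibration. The inclusion of the fat wedge into a product of \(h\) connected spaces is \((h - 1)\)-connected.
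\end{proof}

We often use the following standard remark. Let a simplicial set be the union of subspaces \(Y_e\) indexed by the cells of a regular cell complex, with \(Y_e \subseteq Y_{e'}\) whenever \(e'\) is a face of \(e\). If for every simplex \(u\) the cells \(e\) with \(u \in Y_e\) form a contractible subcomplex, then the union is equivalent to the homotopy colimit \(\bigcup_e e \times Y_e\). For example, ordered partitions of \(\cS\) into \(\lambda\) layers correspond to the faces of the permutohedron of dimension \(|\cS| - \lambda\), and \(X(I)\) is the homotopy colimit of the spaces \(\B U_z(I)\) over these faces. Indeed, the functions \(z\) with \(u \in \B U_z(I)\) form a non-empty open convex cone, and the faces dual to it form a contractible subcomplex.

Now fix \(z\), put \(U = U_z(R)\), and filter \(M\) by the submodules \(\bigoplus_{z_i \geq s} M_i\). A submodule \(W \leq M\) is \textit{echelon} of \textit{type} \(J\) if its associated graded module is \(M_J\), or equivalently if \(W = M_J u\) for some \(u \in U\). Lifting bases of the graded modules, we see that every chain of echelon submodules is a \(U\)-translate of a chain of the modules \(M_J\). Both \(W\) and \(M / W\) are again modules of the kind considered here, with the index sets \(J\) and \(\cS \setminus J\). Their echelon submodules correspond to the echelon submodules of \(M\) below and above \(W\).

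For a family \(\cJ\) of subsets of \(\cS\) let \(P(\cJ)\) be the poset of echelon submodules with types in \(\cJ\). For a simplex \(u\) of \(\B U\) let \(\cJ_u\) be the poset of those \(J \in \cJ\) that no edge of the graph of \(u\) leaves. The nerve of \(\cJ\) is a strict fundamental domain for the action of \(U\) on \(P(\cJ)\), so
\begin{equation} \label{borel}
P(\cJ)_{hU} \simeq \bigcup_u u \times \cJ_u \subseteq \B U \times \cJ.
\end{equation}
In particular, if every non-empty \(\cJ_u\) is contractible, then \(P(\cJ)\) is the homotopy fiber of the inclusion \(\{u \mid \cJ_u \neq \varnothing\} \subseteq \B U\).

\begin{lemma} \label{avoid}
Let \(b \in \cS\). The poset of non-zero echelon submodules with types not containing \(b\) is \((|\cS| - 3)\)-connected.
\end{lemma}
\begin{proof}
Here \(\cJ_u\) has a greatest element unless there is a path from every index to \(b\). In the latter case \(\cJ_u\) is empty and \(\sigma(u)\) is connected. It remains to apply lemma \ref{cells}.
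\end{proof}

\section{Root elimination} \label{sec-elim}

\begin{lemma} \label{no-path}
Suppose that \(z_a < z_b\) and that there are \(d\) layers strictly between \(a\) and \(b\). Let \(X' \subseteq \B U_z(R)\) consist of the simplices without paths from \(a\) to \(b\). Then the pair \((\B U_z(R), X')\) is \(d\)-connected.
\end{lemma}
\begin{proof}
Let \(\cJ = \{J \mid a \in J,\, b \notin J\}\). The poset \(\cJ_u\) has a least element for \(u \in X'\) and is empty otherwise. So the claim is equivalent to \((d - 1)\)-connectedness of \(P = P(\cJ)\). We use induction on \(d\), the case \(d = 0\) being clear. Deleting the indices \(i \neq a, b\) that do not satisfy \(z_a < z_i < z_b\) replaces \(U_z(R)\) by a factor group, and \(X'\) is the preimage of the corresponding subspace. Hence we may assume that there are no such indices.

Let \(L\) be the last layer before \(b\). If \(W \in P\) has type \(J\), then \(W \cap (M_L \oplus M_b)\) is the graph of a linear map \(c_W \colon M_{J \cap L} \to M_b\). Put \(P_0 = \{W \mid c_W = 0\}\) and add the remaining elements \(W\) to \(P_0\) in the order of decreasing \(|J|\). Suppose that \(J\) meets \(d'\) of the layers strictly between \(a\) and \(L\). The link along which \(W\) is attached is the join of two posets.
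\begin{itemize}
\item The lower one consists of the elements of \(P\) inside \(W\) whose types avoid the non-empty set \(\{i \in J \cap L \mid c_W|_{M_i} \neq 0\}\). Merging this set into a single index, we see from the induction hypothesis for \(W\) that this poset is \((d' - 1)\)-connected.
\item The upper one consists of all elements of \(P\) above \(W\). The module \(M / W\) has at least \(d - d'\) indices, so this poset is \((d - d' - 3)\)-connected by lemma \ref{avoid}.
\end{itemize}
The join is \((d - 2)\)-connected, so the inclusion \(P_0 \to P\) is \((d - 1)\)-connected. It remains to check that it is null-homotopic.

For \(W \in P_0\) we have \(W \leq W + M_L = W^\circ \oplus M_L\), where \(W^\circ = (W + M_L) \cap M_{\cS \setminus L}\). Fix bases of \(M_L\) and \(M_b\), and basis vectors \(v \in M_L\), \(f \in M_b\). Let \(\varphi \colon M \to R\) be the coordinate at \(f\), and let \(G\) be the graph of the map \(M_L \to M_b\) that sends \(v\) to \(f\) and the other basis vectors to \(0\). Put
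\[W' = \{w + \varphi(w) v \mid w \in W^\circ\}, \qquad W'' = \{w - \varphi(w) f \mid w \in W^\circ\}.\]
These modules have the same associated graded module as \(W^\circ\), and
\[W^\circ \oplus M_L \geq W' \leq W'' \oplus G \geq W'' \leq W'' \oplus M_L.\]
All terms lie in \(P\) and depend monotonically on \(W\). This is a homotopy that erases the \(f\)-coordinate. After doing this for all \(f\) we arrive at submodules of the single element \(M_{\cS \setminus \{b\}} \in P\).
\end{proof}

Call an ideal \(I\) of a ring \(A\) \textit{good} if \(I = I^2\) and \(I\) is a directed union of principal ideals \(eA\) generated by non-zero-divisors. Lemma \ref{no-path} also holds with \(U_z(I)\) in place of \(U_z(R)\). Indeed, number the layers by consecutive integers \(z_i\). Multiplying the entries \(u_{ij}\) by \(e^{z_j - z_i}\) embeds \(U_z(A)\) into \(U_z(I)\) and preserves the graphs of simplices. The group \(U_z(I)\) is the directed union of the images of these embeddings.

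Let \(\cS = \{1, \ldots, n\}\). If \(\Omega \subseteq \R^n\) is a cone given by conditions of the form \(z_i = z_j\) and \(z_i \leq z_j\), then put \(X^\Omega = \bigcup_{z \in \Omega} \B U_z(I)\). For a partition \(\beta\) of \(\cS\) we write \(X^\beta\) if \(\Omega\) consists of the functions constant on the blocks. This is the Volodin space with the blocks as indices. For an order \(\sigma\) we write \(X^\sigma\) if \(\Omega\) consists of the weakly monotone functions. This is the union of \(\B U_{\sigma'}(I)\) over all orders \(\sigma' \supseteq \sigma\).

\begin{theorem} \label{root-elim}
Let \(I\) be a good ideal. If a partition \(\beta\) has \(c\) blocks, then \(X^\beta \to X_n(I)\) is \((c - 1)\)-connected. If an order \(\sigma\) has \(c\) connected components, then \(X^\sigma \to X_n(I)\) is \((c - 1)\)-connected.
\end{theorem}
\begin{proof}
For the first claim it suffices to merge two blocks \(a\), \(b\) of a partition with \(s\) blocks. Let \(X\) be the Volodin space of this partition. Let \(X^+\) and \(X^-\) consist of the simplices without paths from \(b\) to \(a\) and from \(a\) to \(b\) respectively. Then \(X = X^+ \cup X^-\), and \(X^0 = X^+ \cap X^-\) is the Volodin space of the merged partition. By symmetry it is enough to show that \((X^+, X^0)\) is \((s - 2)\)-connected.

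For a simplex of \(X^+ \setminus X^0\) let \(A\) be the set of indices with a path to \(a\) and \(D\) be the set of indices with a path from \(b\), both of positive length. Let \(N\) be the set of the other indices except \(a\) and \(b\). We attach the simplices to \(X^0\) in the order of increasing \(|A| + |D|\). Those with given \(A\) and \(D\) lie in the union \(Y\) of the spaces \(\B U_z(I)\) with
\[z(A) < z_a < z(N) < z_b < z(D).\]
Restriction to the three intervals \(A \cup \{a\}\), \(\{a\} \cup N \cup \{b\}\), \(\{b\} \cup D\) gives a fibration \(Y \to Y_1 \times Y_2 \times Y_3\). A simplex of \(Y\) is new if and only if its first image has paths to \(a\) from all of \(A\), its second image has a path from \(a\) to \(b\), and its third image has paths from \(b\) to all of \(D\). Thus we attach the preimage of a product of three pairs.

The first and the third pair have relative cells in dimensions at least \(|A|\) and \(|D|\) by lemma \ref{cells}. The second pair is a homotopy colimit over the permutohedron of \(N\). Over a face of dimension \(|N| - d\) there is a \(d\)-connected pair by lemma \ref{no-path}, so the second pair has relative cells in dimensions at least \(|N| + 1\). The sum of the three bounds is \(s - 1\), as required.

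Now let \(\beta\) be the partition into the components of \(\sigma\), so \(X^\beta \subseteq X^\sigma\). For \(c \leq 2\) the second claim follows at once. For \(c \geq 3\) it suffices to show that \(X^\beta \to X^\Omega\) is \((c - 1)\)-connected for every cone \(\Omega\) whose conditions involve only pairs of indices from the same block. We use induction on the number of inequalities. If there are none, then we have just proved this. Otherwise let \(\Omega'\) be obtained by omitting one inequality, \(\Omega^-\) by reversing it, and \(\Omega^0\) by replacing it with the equality. By convexity
\[X^{\Omega'} = X^\Omega \cup X^{\Omega^-}, \qquad X^{\Omega^0} = X^\Omega \cap X^{\Omega^-}.\]
By the induction hypothesis \(X^{\Omega^0} \to X^{\Omega'}\) is \((c - 1)\)-connected, in particular it is an isomorphism on \(\pi_1\). So van Kampen's theorem presents this group as an amalgam over itself, and all four fundamental groups coincide. On the universal covers the homology of \((X^\Omega, X^{\Omega^0})\) is a direct summand of the homology of \((X^{\Omega'}, X^{\Omega^0})\). Hence \(X^{\Omega^0} \to X^\Omega\) is \((c - 1)\)-connected by the Hurewicz theorem.
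\end{proof}

\section{Excision} \label{sec-excision}

We need the following variant of the Blakers--Massey theorem. All fibers, pullbacks and pushouts in it are the homotopy ones.

\begin{lemma} \label{gluing}
Let \(E' \to B'\) and \(\widetilde E \to \widetilde B\) be maps, \(\partial \subseteq \widetilde B\), and \(\widetilde E_\partial\) be the pullback of \(\widetilde E\) to \(\partial\). Given compatible maps \(\partial \to B'\) and \(\widetilde E_\partial \to E'\), put \(B = B' \cup_\partial \widetilde B\) and \(E = E' \cup_{\widetilde E_\partial} \widetilde E\). Suppose that \((\widetilde B, \partial)\) is \((d - 1)\)-connected, \(d \geq 1\), and that at every point of \(\partial\) the map from the fiber of \(\widetilde E \to \widetilde B\) to the fiber of \(E' \to B'\) is \(m\)-connected, \(m \geq 0\). Then at every point of \(B'\) the map from the fiber of \(E' \to B'\) to the fiber of \(E \to B\) is \((m + d - 1)\)-connected.
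\end{lemma}
\begin{proof}
Pullbacks preserve pushouts \cite{Mather}. Pulling everything back to the path space of \(B\), we may assume that \(B\) is contractible. Let \(Z_b\) and \(F_b\) be the fibers of \(E' \to B'\) and \(\widetilde E \to \widetilde B\). Take a fibration over \(E\) with \((m + d - 2)\)-truncated fibers, and denote by \(\Gamma(T)\) the space of its sections over a space \(T \to E\). By obstruction theory it suffices to prove that \(\Gamma(E) \to \Gamma(Z_b)\) is an equivalence for every such fibration and every \(b \in B'\).

The spaces \(\Gamma(Z_b)\) form a fibration \(\mathcal G' \to B'\), and the spaces \(\Gamma(F_b)\) form a fibration \(\widetilde{\mathcal G} \to \widetilde B\). Restriction of sections is a map \(\mathcal G'_\partial \to \widetilde{\mathcal G}_\partial\). Its fibers are \((d - 3)\)-truncated, since \(F_b \to Z_b\) is \(m\)-connected. A point of \(\Gamma(E)\) is a pair of sections of \(\mathcal G'\) and \(\widetilde{\mathcal G}\) with an identification of their images in \(\widetilde{\mathcal G}_\partial\).

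The classifying space for fibrations with \((d - 3)\)-truncated fibers is \((d - 2)\)-truncated, and \(\widetilde{\mathcal G}_\partial \to \widetilde{\mathcal G}\) is \((d - 1)\)-connected. Hence \(\mathcal G'_\partial \to \widetilde{\mathcal G}_\partial\) extends to a fibration \(\mathcal G'' \to \widetilde{\mathcal G}\) with \((d - 3)\)-truncated fibers. For the same reason a lift of a section of \(\widetilde{\mathcal G}\) to \(\mathcal G''\) over \(\partial\) extends to \(\widetilde B\) uniquely up to a contractible choice. Thus \(\Gamma(E)\) is the space of sections of the fibration over \(B\) glued from \(\mathcal G'\) and \(\mathcal G''\). Since \(B\) is contractible, this space is equivalent to the fiber \(\Gamma(Z_b)\).
\end{proof}

\begin{prop} \label{fiber}
If \(I\) is a good ideal of \(A\), then the map from \(X_n(I)\) to the homotopy fiber of \(X_n(A) \to X_n(A / I)\) is \((n - 2)\)-connected.
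\end{prop}
\begin{proof}
Build \(X_n(A / I)\) from a point by attaching the pairs \((\B U_\sigma(A / I), \partial \B U_\sigma(A / I))\) in the order of increasing \(\sigma\), and filter \(X_n(A)\) by the preimages. The preimage of the point is \(X_n(I)\). At the step \(\sigma\) we attach the union \(\widetilde E\) of the spaces \(\B H_{\sigma'}\) for \(\sigma' \supseteq \sigma\), where \(H_{\sigma'}\) is the preimage of \(U_\sigma(A / I)\) in \(U_{\sigma'}(A)\). Each \(\B H_{\sigma'} \to \B U_\sigma(A / I)\) is a fibration with the fiber \(\B U_{\sigma'}(I)\), and this finite family of subspaces is closed under intersections. So preimages under \(\widetilde E \to \B U_\sigma(A / I)\) are homotopy pullbacks, and the homotopy fiber is \(X^\sigma\).

Let \(\sigma\) have \(c \leq n - 1\) components. By lemma \ref{cells}, theorem \ref{root-elim}, and the claim for the previous step, we may apply lemma \ref{gluing} with \(d = n - c\) and \(m = c - 1\). Here \(m + d - 1 = n - 2\).
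\end{proof}

\begin{theorem} \label{excision}
Let \(R \to R'\) be a ring homomorphism and \(f \in R\) be a non-zero-divisor in both rings such that \(R / f^k R \cong R' / f^k R'\) for all \(k\). Then for \(1 \leq i \leq n - 3\) the map
\[\ker\bigl(\pi_i V_n(R) \to \pi_i V_n(R_f)\bigr) \to \ker\bigl(\pi_i V_n(R') \to \pi_i V_n(R'_f)\bigr)\]
is surjective.
\end{theorem}
\begin{proof}
Let \(A = \varinjlim_k \prod_{m \geq k} R\) be the ring of germs of sequences. Let \(I\) be the union of its ideals generated by the sequences \((f^{\omega_m})_m\) with \(\omega_m \to \infty\). Multiplication by \(f\) is bijective on \(I\), and \(I\) is a good ideal of both \(A\) and \(A_f\). Put \(\overline A = A / I\). Define \(A'\), \(I'\), \(\overline{A'}\) in the same way using \(R'\). Then \(\overline A \cong \overline{A'}\).

Consider the square formed by the rings \(A\), \(A_f\), \(\overline A\), \(\overline A_f\). After applying \(X_n\) its total homotopy fiber is \((n - 3)\)-connected, since by proposition \ref{fiber} the fibers of \(X_n(A) \to X_n(\overline A)\) and \(X_n(A_f) \to X_n(\overline A_f)\) receive compatible \((n - 2)\)-connected maps from \(X_n(I)\). After applying \(\B\glin_n\) the total fiber at the base point is contractible, since the square of groups is Cartesian. So after applying \(V_n\) the total fiber is \((n - 3)\)-connected.

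Denote the homotopy fiber of \(V_n(T) \to V_n(T_f)\) by \(\Phi(T)\). We have shown that \(\pi_i \Phi(A) \cong \pi_i \Phi(\overline A)\) for \(1 \leq i \leq n - 3\). The same holds for \(A'\), so \(\pi_i \Phi(A) \cong \pi_i \Phi(A')\). Hence for any \(g'\) in the second kernel there is \(g \in \pi_i V_n(A)\) that vanishes over \(A_f\) and coincides with \(g'\) over \(A'\). Such an element already exists over some \(\prod_{m \geq k} R\), and it remains to project it to one factor.
\end{proof}

Recall Suslin's stability theorem \cite[theorem 4.1]{SuslinStability}: for any ring \(R\) of stable rank \(\sr(R)\) the map \(\K_{i, n}(R) \to \K_{i, n + 1}(R)\) is bijective for \(n \geq \sr(R) + i\). The colimit of these groups is naturally isomorphic to Quillen's \(\K_i(R)\) \cite{SuslinEquivalence}.

\begin{theorem} \label{dedekind}
If \(R\) is a Dedekind domain and \(2 \leq i \leq n - 2\), then \(\K_{i, n}(R[t]) \cong \K_{i, n}(R) \cong \K_i(R)\).
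\end{theorem}
\begin{proof}
Write \(K = \K_{i, n}\). The second isomorphism holds because \(\sr(R) \leq 2\). For the first one we have to show that every \(g \in K(R[t])\) with \(g(0) = 1\) is trivial.

Suppose first that \(R\) is a discrete valuation ring with a uniformizer \(\varpi\). Then \(\sr(R[t]) \leq 2\). Indeed, let \((a, b, c)\) be unimodular. Possibly after exchanging \(a\) and \(b\), there is \(x\) such that \(a' = a + xc\) is not divisible by \(\varpi\). The ring \(R[t] / (a')\) is semi-local, so \(b + yc\) is invertible in it for some \(y\). Now the claim follows from stability and Quillen's isomorphism \(\K_i(R[t]) \cong \K_i(R)\) \cite{QuillenHigher}. The same argument applies to fields.

For the general case we use Quillen's patching. Let \(S\) be a domain and \(0 \neq f \in S\). Suppose that \(h \in K(S[v])\) vanishes at \(v = 0\) and over \(S_f[v]\). Apply theorem \ref{excision} to \(S \to S' = S + v S_f[v]\). The image of \(h\) in \(K(S')\) comes from \(K(S)\), so it is trivial, as we see by putting \(v = 0\). The ring \(S'\) is the colimit of copies of \(S[v]\) along the maps \(v \mapsto fv\). Hence \(h(f^N v) = 1\) for large \(N\).

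By the local case \(g\) vanishes over \(R_f[t]\) for all \(f\) from a finite set of non-zero elements generating the unit ideal. Taking \(S = R[t, u]\) and \(h = g((u + v) t)\, g(ut)^{-1}\), we get \(g((u + f^N v) t) = g(ut)\) for each of them. Since \(1\) is a linear combination of the elements \(f^N\), it follows that \(g(t) = g(0) = 1\).
\end{proof}

\section{Hemisphere complexes over rings} \label{sec-hemi}

In this section \(R\) is any ring, \(\cS = \{1, \ldots, n\}\), \(M_i = R e_i\), and \(z\) is a fixed function with \(\lambda\) layers. For a family \(\cJ\) of proper non-empty subsets of \(\cS\) let \(C(\cJ)\) be the following complex of abelian groups. In degree \(k\) it is freely generated by the \textit{flags} \(0 = Y_0 < \ldots < Y_k = M\) with \(Y_1, \ldots, Y_{k - 1} \in P(\cJ)\). The differential is the alternating sum of the deletions of \(Y_1, \ldots, Y_{k - 1}\). Thus \(H_k(C(\cJ)) = \widetilde H_{k - 2}(P(\cJ))\). We say that a complex \textit{starts in degree} \(m\) if its homology vanishes in all degrees \(< m\).

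If a new type \(J\) is added to \(\cJ\), then the quotient of the new complex by the old one is
\begin{equation} \label{add-type}
\bigoplus_{W \text{ of type } J} C(\cJ_{< J}) \otimes C(\cJ_{> J}).
\end{equation}
Here the factors are formed in \(W\) and \(M / W\) from the members of \(\cJ\) below and above \(J\). For a function \(w \colon \cS \to \R\) we call \(w(J) = \sum_{i \in J} w_i\) the \textit{weight} of \(J\), and also of every echelon submodule of type \(J\).

\begin{lemma} \label{large}
If \(w(\cS) \neq 0\) and \(\cJ = \{J \mid w(J) > \min(0, w(\cS))\}\), then \(C(\cJ)\) starts in degree \(n\).
\end{lemma}
\begin{proof}
Filter the mapping cone of the projection of (\ref{borel}) to \(\B U\) by the orders \(\sigma(u)\), and take homology with coefficients in \(\Z[U]\). The result is \(\widetilde H_{* - 1}(P(\cJ))\). By lemma \ref{cells} it suffices to show that \(\widetilde H_i(\cJ_u) = 0\) for \(i < c - 2\), where \(c\) is the number of components of \(\sigma(u)\).

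Let \(F \subseteq \R^n / \R(1, \ldots, 1)\) be the cone of functions weakly monotone for \(\sigma(u)\). It has dimension \(n - 1\), and the largest subspace \(\Lambda \subseteq F\) has dimension \(c - 1\). The chains of characteristic vectors \(1_J \in F\) triangulate it. Put
\[\varphi(x) = \sum_i w_i x_i - w(\cS) \min_i x_i\]
if \(w(\cS) > 0\), and use the maximum instead of the minimum otherwise. This function is convex, linear on the simplicial cones, and \(\varphi(1_J) > 0\) if and only if \(J \in \cJ\). Hence \(\cJ_u \simeq F \setminus K\) for \(K = \{x \in F \mid \varphi(x) \leq 0\}\). The closed convex cone \(K\) contains no lines, since \(\varphi(x) + \varphi(-x) > 0\) for \(x \neq 0\). By duality in the interior \(F^\circ\) we have
\[\widetilde H_i(F \setminus K) \cong H_c^{n - 2 - i}(K \cap F^\circ),\]
where the subscript on the right means compact supports. The fibers of the projection \(K \cap F^\circ \to F / \Lambda\) are closed convex sets without lines, so they have no such cohomology in positive degrees. Therefore the right-hand side vanishes for \(n - 2 - i > n - c\).
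\end{proof}

If \(p(\cS) = 0\), then we write \(C^>(p)\) and \(C^\geq(p)\) for the complexes of the families \(\{J \mid p(J) > 0\}\) and \(\{J \mid p(J) \geq 0\}\). The second one starts in degree \(n\) by lemma \ref{large} applied to \(w = p + \varepsilon\) for a small constant \(\varepsilon > 0\).

Say that two consecutive layers \(\ell < \ell'\) form a \textit{descent} if \(\max_\ell p > \min_{\ell'} p\). Say that they form a \textit{tie} if each consists of one index and their weights are equal.

\begin{lemma} \label{retract}
Suppose that \(p(\cS) = 0\) and that every set of weight zero is a union of layers. Suppose also that each pair of consecutive layers is a descent or a tie, and that there is at least one descent. Then \(C^>(p)\) is a retract of \(C^\geq(p)\).
\end{lemma}
\begin{proof}
Call the echelon submodules of weight zero other than \(0\) and \(M\) \textit{equatorial}. The \textit{length} of a flag is the number of its equatorial members. These members cut the flag into \textit{blocks}, so they determine a partition of the set of layers. We construct endomorphisms of \(C^\geq(p)\) that are identical on \(C^>(p)\) and do not increase the length.

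\textit{Shuffles.} For a flag \(Y\) with types \(J_l\) put \(V_l = Y_l \cap M_{\cS \setminus J_{l - 1}}\). The module \(V_l\) has a basis indexed by \(J_l \setminus J_{l - 1}\), where the vector with the index \(i\) equals \(e_i\) modulo later layers. So \(M = \bigoplus_l V_l\), every sum of the modules \(V_l\) is echelon, and
\begin{equation} \label{pieces}
V_{h + 1} \oplus \ldots \oplus V_l = Y_l \cap M_{\cS \setminus J_h} \text{ for } h < l.
\end{equation}
For a permutation \(\pi\) let \(\pi Y\) be the flag of partial sums of the modules \(V_l\) taken in the order given by \(\pi\). Let \(\rev(\pi)\) be the set of all \(l\) such that \(V_{l + 1}\) precedes \(V_l\) in this order.

Let \(\mathbf W\) be a chain of equatorial submodules. Put \(\Sh_{\mathbf W}(Y) = 0\) if \(\mathbf W\) is not a part of \(Y\), and otherwise
\[\Sh_{\mathbf W}(Y) = \sum_{\rev(\pi) \subseteq \{l \mid Y_l \in \mathbf W\}} \sgn(\pi)\, \pi Y.\]
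This is a chain map. Indeed, \(\mathbf W\) determines a direct decomposition of \(M\) by the above construction. By (\ref{pieces}), \(\Sh_{\mathbf W}\) is the projection to the tensor product of the flag complexes of the summands, followed by the usual shuffle product.

Each member of \(\pi Y\) is a sum of initial parts of the segments into which \(\mathbf W\) cuts \(Y\). These parts have non-negative weights, so \(\Sh_{\mathbf W}\) preserves \(C^\geq(p)\). Moreover, such a sum is equatorial only if it is a sum of blocks of \(Y\). Hence the length of \(\pi Y\) is at most the length of \(Y\), with equality only if \(\pi\) permutes the blocks as wholes.

For a set \(\cW\) of equatorial submodules put \(Q_{\cW} = \sum_{\mathbf W} (-1)^{|\mathbf W|} \Sh_{\mathbf W}\), where \(\mathbf W\) runs over all chains in \(\cW\) including the empty one. By inclusion--exclusion
\begin{equation} \label{reverse}
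Q_{\cW}(Y) = \pm \sum_{\rev(\pi) = \{l \mid Y_l \in \cW\}} \sgn(\pi)\, \pi Y,
\end{equation}
and \(Q_{\cW}\) fixes the flags not meeting \(\cW\).

Fix consecutive layers \(\ell < \ell'\). Let \(\cW^+\) consist of the equatorial submodules whose types contain \(\ell\) but not \(\ell'\), and let \(\cW^-\) be defined by the opposite condition. A flag meets \(\cW^+\) if and only if the block of \(\ell\) precedes the block of \(\ell'\). In this case its members in \(\cW^+\) are all the boundaries between these two blocks. By (\ref{reverse}), in every term of \(Q_{\cW^+}(Y)\) of the same length as \(Y\) the two blocks occur in the opposite order. The same applies to \(\cW^-\).

\textit{Twisting.} Choose \(a \in \ell\) of maximal weight and \(b \in \ell'\) of minimal weight, so \(p_a \geq p_b\). A submodule of \(M\) induces a submodule of the subquotient \(M_\ell \oplus M_{\ell'}\) of the filtration, which we call its \textit{trace}. The trace of \(W \in \cW^+\) is the graph of a linear map \(c \colon M_\ell \to M_{\ell'}\). This divides \(\cW^+\) into subsets \(\cW^+_c\), and a flag meets at most one of them.

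Put \(v_i = e_i + e_i c\) for \(i \in \ell\) and \(v_i = e_i\) for the other indices. Let \(g_c\) be the automorphism of \(M\) that sends \(v_b\) to \(v_b + v_a\) and fixes the other \(v_i\). It preserves the filtration obtained by merging \(\ell\) with \(\ell'\), and it acts trivially on the other graded pieces. Suppose that the trace of an echelon submodule \(W\) is spanned by some of the vectors \(v_i\). Then \(g_c W\) is also echelon. It has the same type as \(W\), except that \(b\) is replaced by \(a\) if the type of \(W\) contains \(b\) but not \(a\). In particular, the weight does not decrease.

If \(Y\) meets \(\cW^+_c\), then the traces of all members of all \(\pi Y\) are spanned by some of the \(v_i\). For the members of \(Y\) itself, a trace containing \(v_b\) also contains \(v_a\). So \(g_c\) permutes the flags meeting \(\cW^+_c\) and preserves their types. Define
\[T(Y) = g_c\, Q_{\cW^+}(g_c^{-1} Y) \text{ if \(Y\) meets } \cW^+_c, \qquad T(Y) = Y \text{ if \(Y\) does not meet } \cW^+.\]
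This is a chain map, since it is the sum of the identity and the chain maps \((-1)^{|\mathbf W|} g_c \Sh_{\mathbf W} g_c^{-1}\) for non-empty chains \(\mathbf W \subseteq \cW^+_c\). The latter are understood to vanish on the flags not meeting \(\cW^+_c\). The map \(T\) preserves \(C^\geq(p)\) and does not increase the length.

\textit{Conclusion.} Consider the action of \(T \circ Q_{\cW^-}\) modulo flags of smaller length. It fixes a flag if \(\ell\) and \(\ell'\) lie in the same block. Otherwise \(Q_{\cW^-}\) puts the block of \(\ell\) before the block of \(\ell'\), and \(Q_{\cW^+}\) inside \(T\) reverses this order. Then \(g_c\) replaces \(b\) by \(a\) in at least one equatorial member. For a descent this member gets a positive weight, so the flag is killed. For a tie we get a combination of flags whose partition is obtained from the original one by the transposition of \(\ell\) and \(\ell'\).

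The descents divide the layers into at least two runs of ties. For every partition with at least two parts there are two consecutive runs containing layers from different parts. By transpositions inside the runs we may move these two layers next to the descent between the runs, and then kill all flags with this partition. The operators for ties only permute the partitions, and the operators for descents do not create new ones. Hence the partitions may be killed one after another, and some composition of our operators decreases the length of every flag of positive length. A sufficiently high power of it is the required retraction.
\end{proof}

Call \(p \colon \cS \to \R\) \textit{dominant} if \(p(\cS) = 0\) and \(p_i \geq p_j\) whenever \(z_i \leq z_j\). In particular, such a function is constant on the layers.

\begin{prop} \label{hemisphere}
Let \(p\) be dominant, \(\iota\) be an index with \(p_\iota \neq 0\), and \(q \colon \cS \to \R\) be any function. Put
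\[\cJ = \{J \mid p(J) > 0\} \cup \{J \mid \iota \notin J,\, p(J) = 0,\, q(J) > 0\}.\]
Then \(C(\cJ)\) starts in degree \(\lambda\).
\end{prop}
\begin{proof}
We use induction on \(n\). Let \(\lambda(J)\) be the number of layers meeting \(J\), and put \(p' = p + \varepsilon q\) for a sufficiently small \(\varepsilon > 0\).

Starting from \(C^>(p)\), add the types from the second family in the order of increasing size. In (\ref{add-type}) the first factor is defined by \(p' > 0\) and has positive total weight \(p'(J)\), so it starts in degree \(|J| \geq \lambda(J)\) by lemma \ref{large}. The second factor is the complex \(C^>\) for the restriction of \(p\) to \(\cS \setminus J\), which is dominant and non-zero. By induction it starts in degree \(\lambda(\cS \setminus J)\). Hence (\ref{add-type}) starts in degree \(\lambda\), and even in degree \(\lambda + 1\) if \(J\) is not a union of layers. In particular, it suffices to prove that \(C^>(p)\) starts in degree \(\lambda\).

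To do this, choose \(q\) such that \(q(J) = 0\) holds precisely for the unions of layers. Form \(\cJ\) as above, and then add the types \(J \ni \iota\) with \(p(J) = 0\) and \(q(J) > 0\) in the order of decreasing size. The result is \(C^>(p')\). Now the first factor in (\ref{add-type}) is the complex from the statement for the index set \(J\), so it starts in degree \(\lambda(J)\) by induction. The second factor is defined by \(p' > -p'(J) = p'(\cS \setminus J)\) and has negative total weight, so it starts in degree \(n - |J|\) by lemma \ref{large}.

None of the types added in the two stages is a union of layers, so \(C^>(p') / C^>(p)\) starts in degree \(\lambda + 1\). Thus \(H_k(C^>(p)) \to H_k(C^>(p'))\) is injective for \(k < \lambda\). Finally, \(p'\) satisfies the conditions of lemma \ref{retract}. Indeed, \(q\) vanishes on one-element layers and takes values of both signs on each of the others, and there is a descent because \(p \neq 0\). So \(C^>(p')\) is a retract of \(C^\geq(p')\), which starts in degree \(n\).
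\end{proof}

\section{Reduction of degrees} \label{sec-degree}

Let \(R\) be a ring and \(\Gamma = \elem_n(R[t])\). Fix \(y \in \R^n\) with \(|y_i - y_j| < 1\) and with \(\lambda \geq 2\) layers. Let \(\mathbb A = \R^n / \R(1, \ldots, 1)\) with the Euclidean norm of the hyperplane \(\sum x_i = 0\). It is triangulated in the standard way: the vertices are the classes of \(x \in \Z^n\), and the simplices containing \(x\) are given by the vertices \(x + 1_J\) for chains of proper non-empty subsets \(J\). For a vertex \(x\) put
\[U_{x, y} = \{u \in \Gamma \mid u(0) \in U_y(R),\, \deg u_{ij} \leq x_j - x_i \text{ for all } i, j\},\]
where \(\deg 0 = -\infty\). This is a subgroup of \(U_{x + y}(R[t])\). For a simplex of \(\mathbb A\) take the intersection of the groups of its vertices. Let \(\cX = \cX_y\) be the simplicial complex with an action of \(\Gamma\), the strict fundamental domain \(\mathbb A\), and these stabilizers. It projects onto \(\mathbb A\). We say that a chain \textit{lies over} a set of vertices of \(\mathbb A\) if all vertices of its simplices project into this set. Let \(\cX(\rho)\) be the full subcomplex over the vertices of norm \(\leq \rho\).

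Taking the coefficient of \(t^{x_j - x_i}\) in each \(u_{ij}\) is a surjective homomorphism \(U_{x, y} \to U_z(R)\), where \(z = x + y\). An element of \(U_{x, y}\) fixes \(x + 1_J\) if and only if its image stabilizes \(M_J\). So the link of a vertex of \(\cX\) over \(x\) is the poset of proper non-zero echelon submodules for \(z\), where the type \(J\) corresponds to the neighbor \(x + 1_J\). The function \(z\) has at least \(\lambda\) layers.

Denote by \(B_L(x)\) the set of vertices \(x + v\) with \(\max_i v_i - \min_i v_i \leq L\).

\begin{lemma} \label{push}
For every \(L\) there are \(L'\) and \(\rho_0\) with the following property. Let \(x\) be a vertex with \(\|x\| \geq \rho_0\), \(s \geq \|x\| - n\), and \(0 \leq i \leq \lambda - 2\). Let \(c\) be an \(i\)-chain of \(\cX\) over \(B_L(x)\) such that \(\partial c\) lies in \(\cX(s)\). Then \(c = c' + \partial h\), where \(c'\) and \(h\) lie over \(B_{L'}(x)\) and \(c'\) lies in \(\cX(s + 1)\).
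\end{lemma}
\begin{proof}
By compactness of the unit sphere it suffices to consider those \(x\) whose direction is close to a given unit vector \(\xi\), and to let \(L'\) and \(\rho_0\) depend on \(\xi\). Put \(p = -\xi\) and choose \(\iota\) with \(p_\iota \neq 0\). Let \(\delta\) be the least non-zero value of \(|p(J)|\), and let \(L' = 2L + 2(nL + n) / \delta + 2\). Define
\[\beta(x') = \|x\| + \langle \xi, x' - x \rangle.\]
If \(\|x\|\) is large and the direction of \(x\) is sufficiently close to \(\xi\), then for all \(x' \in B_{L'}(x)\) we have \(|\beta(x') - \|x'\|| \leq 1/2\), and \(p\) is dominant for \(z = x' + y\).

Put \(b = s + 1/2\) and \(b^+ = \|x\| + nL\). Write the vertices as \(x' = x + v\) with \(v_\iota = 0\), and consider the finite sets
\begin{align*}
\Omega_0 &= \{x' \in B_{L'}(x) \mid \beta(x') \leq b\}, \\
\Omega &= \{x' \mid b < \beta(x') \leq b^+,\, |v_j| \leq L + (b^+ - \beta(x')) / \delta \text{ for all } j\}.
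\end{align*}
The vertices of \(\Omega\) and their neighbors lie in \(B_{L'}(x)\). The chain \(c\) lies over \(\Omega_0 \cup \Omega\), and \(\partial c\) lies over \(\Omega_0\). So it is enough to show that the pair of full subcomplexes over \(\Omega_0 \cup \Omega\) and \(\Omega_0\) has no homology in degrees \(\leq \lambda - 2\).

Add the vertices \(x' \in \Omega\) in the order of increasing \(\beta\), and for equal \(\beta\) in the order of decreasing \(\sum_j v_j\). If \(p(J) > 0\), then \(\beta\) drops by at least \(\delta\) at the neighbor \(x' + 1_J\) and the coordinates \(v_j\) change by at most \(1\). So this neighbor is already present. If \(p(J) < 0\), then it is absent. If \(p(J) = 0\), then it is present if and only if \(J \subseteq N\), where \(N\) is the set of all \(j \neq \iota\) such that \(v_j + 1\) still satisfies the bound in the definition of \(\Omega\).

Thus every vertex over \(x'\) is attached along the poset \(P(\cJ)\) from proposition \ref{hemisphere}, where \(q = 1\) on \(N\) and \(q = -n\) outside \(N\). This poset has no reduced homology in degrees \(\leq \lambda - 3\).
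\end{proof}

\begin{prop} \label{bounded}
For all sufficiently large \(\rho\) the map \(H_i(\cX, \cX(\rho)) \to H_i(\cX, \cX(\rho + n))\) is zero for \(i \leq \lambda - 2\).
\end{prop}
\begin{proof}
Let \(m = \lambda - 2\), and denote by \(|\tau|\) the largest norm of a vertex of a simplex \(\tau\). By induction on \(i \leq m\) we define an \((i + 1)\)-chain \(H\tau\) for every \(i\)-simplex \(\tau\), and put \(\Psi = 1 - \partial H - H \partial\). We require that \(H\tau = 0\) for \(|\tau| \leq \rho\), that \(H\tau\) lies over a neighborhood of the projection of \(\tau\) of a radius independent of \(\tau\) and \(\rho\), and that
\[\Psi\tau \text{ lies in } \cX\bigl(\max(\rho, |\tau| - m - 1) + i\bigr).\]
Suppose that \(|\tau| > \rho\), and let \(x\) be the projection of a vertex of \(\tau\) of the largest norm. The chain \(c = \tau - H \partial \tau\) lies over \(B_L(x)\) for some \(L\) depending only on \(i\). Its boundary \(\Psi \partial \tau\) lies in \(\cX(s)\) for \(s = \max(\rho, |\tau| - m - 1) + i - 1 \geq \|x\| - n\). If \(\rho\) is large, then lemma \ref{push} applies, and we take \(H\tau = h\), so that \(\Psi\tau = c'\).

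In all dimensions \(\leq m\) the chain \(\Psi\tau\) lies in \(\cX(\max(\rho + m, |\tau| - 1))\). Now let \(c\) be a chain of dimension \(\leq m\) with the boundary in \(\cX(\rho)\). Then \(c - \Psi c = \partial H c\), and \(\Psi^k c\) lies in \(\cX(\rho + m)\) for large \(k\).
\end{proof}

\section{Finiteness properties} \label{sec-main}

We use the criteria of Bieri--Eckmann \cite{BieriEckmann} and Brown \cite{Brown} in the following form. For a group \(\Gamma\), a set \(\Lambda\), and a non-negatively graded complex \(E\) of \(\Z\Gamma\)-modules let \(D(E)\) be the cone of
\[\Bigl(\prod_\Lambda \Z\Gamma\Bigr) \otimes^{\mathbb L}_{\Z\Gamma} E \to \prod_\Lambda E.\]
This functor is exact, and \(D(E)\) has no homology in negative degrees. Say that \(E\) is \(m\)-\textit{finite} if \(H_i(D(E)) = 0\) for all \(i \leq m\) and all \(\Lambda\). By \cite{BieriEckmann}, a module is \(m\)-finite if and only if it is of type \(\FP_m\). If \(E\) is a directed union of subcomplexes \(E_\rho\) with acyclic \(D(E_\rho)\), then
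\begin{equation} \label{brown}
H_i(D(E)) \cong \varinjlim_\rho \prod_\Lambda H_i(E / E_\rho),
\end{equation}
since the derived tensor product commutes with directed colimits. The condition on \(E_\rho\) holds for the chain complex of a cocompact \(\Gamma\)-complex with stabilizers of type \(\FP_\infty\).

\begin{prop} \label{volodin-finite}
Let \(R\) be a ring with finitely generated additive group, \(\Gamma = \elem_n(R[t])\), and \(V\) be the component of \(1\) in \(V_n(R[t])\). Then the complex of \(\Z\Gamma\)-modules \(C_*(V)\) is \((n - 2)\)-finite.
\end{prop}
\begin{proof}
The group \(\Gamma\) acts freely on \(V\) with the quotient \(X_n(R[t])\). Represent each face of the permutohedron by a function \(y\) with \(|y_i - y_j| < 1\), and let \(W_y \subseteq X_n(R[t])\) consist of the simplices \(u\) with \(u(0) \in \B U_y(R)\). By the remark in section \ref{sec-volodin}, \(X_n(R[t])\) is the homotopy colimit of the spaces \(W_y\).

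Next, \(W_y = \bigcup_x \B U_{x, y}\). For a simplex \(u\) of \(W_y\) the vertices \(x\) with \(u \in \B U_{x, y}\) are given by inequalities of the form \(x_j - x_i \geq d_{ij}\) along the edges of its acyclic graph. So they span a non-empty convex subcomplex of \(\mathbb A\). By the same remark \(W_y\) is the homotopy quotient of \(\cX_y\) by \(\Gamma\). It follows that \(C_*(V)\) is an iterated extension, in the derived category, of finitely many complexes \(C_*(\cX_y)\). The complex for \(y\) with \(\lambda\) layers is shifted by \(n - \lambda\), so it suffices to show that it is \((\lambda - 2)\)-finite.

For \(\lambda = 1\) there is nothing to prove. For \(\lambda \geq 2\) notice that the subcomplexes \(\cX_y(\rho)\) are cocompact and their stabilizers are finitely generated nilpotent groups. So the claim follows from (\ref{brown}) and proposition \ref{bounded}.
\end{proof}

\begin{theorem} \label{main}
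Let \(\cO\) be the ring of integers of a number field and \(n \geq 2\). Then \(\slin_n(\cO[t])\) is of type \(\FF_{n - 2}\), but not of type \(\FP_{n - 1}\).
\end{theorem}
\begin{proof}
Put \(\Gamma = \slin_n(\cO[t])\). In the first claim we may assume that \(n \geq 3\). Then \(\Gamma = \elem_n(\cO[t])\) by \cite{SuslinSL} and the equality \(\mathrm{SK}_1(\cO) = 0\) \cite{BassMilnorSerre}. Let \(V\) be as in proposition \ref{volodin-finite}. By theorem \ref{dedekind} we have \(\pi_j V \cong \K_{j + 1}(\cO)\) for \(1 \leq j \leq n - 3\), and these are finitely generated abelian groups by \cite{QuillenFinite}. Hence the groups \(H_j(V)\) are finitely generated for \(j \leq n - 3\).

We show that \(\Gamma\) is of type \(\FP_m\) for \(m \leq n - 2\) by induction on \(m\). Suppose that it is of type \(\FP_{m - 1}\). Then so is every \(\Gamma\)-module that is finitely generated over \(\Z\). Consider the exact triangle
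\[E \to C_*(V) \to \Z,\]
where \(E\) has the homology \(H_j(V)\) in degrees \(j \geq 1\) and no other homology. The modules \(H_j(V)\) for \(1 \leq j \leq n - 3\) are \((m - 1)\)-finite, and the remaining ones lie in degrees \(\geq n - 2 \geq m\). So \(E\) is \((m - 1)\)-finite. Since \(C_*(V)\) is \(m\)-finite by proposition \ref{volodin-finite}, so is \(\Z\).

For \(n = 3\) this means that \(\Gamma\) is finitely generated. For \(n \geq 4\) the group \(\stlin_n(\cO[t])\) is finitely presented \cite{RehmannSoule, KrsticMcCool}, and the kernel \(\pi_1 V\) of its projection to \(\Gamma\) is finitely generated. So \(\Gamma\) is finitely presented, and a finitely presented group of type \(\FP_{n - 2}\) is of type \(\FF_{n - 2}\).

The second claim is known \cite{BMW, Gandini}, and we recall Gandini's argument. Let \(F\) be the fraction field of \(\cO\). The group \(\Gamma\) acts on the Bruhat--Tits building of \(\slin_n(F((t^{-1})))\), which is contractible of dimension \(n - 1\). The stabilizer of a simplex consists of the elements of determinant \(1\) in an order of a finite-dimensional \(F\)-algebra. It is an arithmetic group, so it is of type \(\FP_\infty\) and has finite virtual cohomological dimension \cite{BorelSerre}. Exhausting the building by cocompact subcomplexes, we get from (\ref{brown}) that \(H_i(D(\Z)) = 0\) for \(i \geq n\).

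If \(\Gamma\) were of type \(\FP_{n - 1}\), then it would be of type \(\FP_\infty\), and so would a torsion-free subgroup of finite index. The action on the building shows that this subgroup belongs to Kropholler's class \(\mathbf H \mathfrak F\). Torsion-free groups of type \(\FP_\infty\) in this class have finite cohomological dimension \cite{Kropholler}. But our subgroup meets a root subgroup \(\cO[t]\) in a free abelian group of infinite rank, a contradiction.
\end{proof}

\end{document}
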